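# Order of vanishing is a Toeplitz operator: a strong Szegő theorem and complete asymptotics for partial Bergman kernels

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $L\to M$ be a positive line bundle and $Y\subset M$ a complex submanifold. We prove that the projection onto the holomorphic sections of $L^k$ vanishing to order $j$ along $Y$ is, up to $O(k^{-\infty})$, a spectral projection of a Toeplitz operator. Neither symmetry nor analyticity is assumed. The result holds whenever the associated geodesic ray is regular at the level $j/k$. This covers all small levels for arbitrary smooth metrics and, as we show, all levels for polynomials on $\mathbb C^m$ with a uniformly convex weight. In every dimension we deduce a strong Szegő theorem, Gaussian fluctuations of the filled quantum Hall state with an $H^{1/2}$ edge term, and complete expansions of the density and the free energy.

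---

Let $(L,h)\to(M,\omega)$ be a positive Hermitian line bundle over a compact connected Kähler manifold of dimension $m$. We write $h=e^{-\varphi}$, $\omega=i\partial\bar\partial\varphi$ and $dV=\omega^m/m!$. The space $\mathcal H_k=H^0(M,L^k)$ carries the inner product defined by $h^k$ and a smooth volume form $\nu$, and $\Pi_k$ is its Bergman projection. Let $Y\subset M$ be a connected closed complex submanifold of codimension $q\ge1$, and put

$$\mathcal F^j_k=\{s\in\mathcal H_k:\operatorname{ord}_Ys\ge j\}.$$

Let $\Pi^j_k$ be the orthogonal projection onto $\mathcal F_k^j$. Its density is $\Pi_k^j(x)=\sum_a|s_a(x)|^2_{h^k}$, where $(s_a)$ is an orthonormal basis of $\mathcal F^j_k$. The *order of vanishing operator*

$$A_k=\sum_{j\ge1}\Pi^j_k$$

acts on $\mathcal F^j_k\ominus\mathcal F^{j+1}_k$ as multiplication by $j$.

Zelditch and Zhou [ZZ2] studied a different class of partial Bergman kernels, the spectral projections of Toeplitz operators. They observed that the edge of $\Pi^j_k$ was understood only in the presence of a holomorphic circle action, since only then was $\Pi^j_k$ known to be spectral. We show that it is spectral without any symmetry.

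The Hamiltonian comes from a Monge–Ampère equation. Let $\mathcal M=(M\times\mathbb C^*)\sqcup N_Y$ be the deformation to the normal bundle, with projection $t:\mathcal M\to\mathbb C$. If $(y,z)$ are coordinates on $M$ with $Y=\{z=0\}$, then $(y,\eta=z/t,t)$ are coordinates on $\mathcal M$. We pull $L$ back to $\mathcal M$. A section $s\in\mathcal H_k$ lies in $\mathcal F^j_k$ exactly when $t^{-j}s$ extends holomorphically across $N_Y$, or equivalently across some nonempty open subset of $N_Y$.

Fix a large constant $c$ with $\mathcal F^j_k=0$ for $j>ck$. A *competitor* is a plurisubharmonic (psh) weight $\Psi$ on $L$ over $\mathcal M\cap\{|t|<1\}$ with $\Psi\le\varphi-c\log|t|^2$. The *geodesic ray* $\Phi$ is the upper semicontinuous regularization, on $M\times\mathbb D^*$, of the supremum of all competitors. It is psh, invariant under rotation of $t$, and satisfies

$$\varphi\le\Phi\le\varphi-c\log|t|^2. \tag{0.1}$$

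It is therefore convex in $r=-\log|t|^2$, and we set

$$H=\partial_r\Phi|_{r=0+}.$$

By the Legendre duality of [RW1], $\{H\ge\tau\}$ is Berman's allowed region [Be1] for sections vanishing to order $\tau k$.

**Definition.** A *regular region* is a nonempty, rotation invariant, relatively open set $V\subset\mathcal M\cap\{|t|\le1\}$ such that:

- **(R1)** $\Phi$ extends smoothly to $V$, is strictly psh on the fibres $V_t$, and satisfies $(\partial\bar\partial\Phi)^{m+1}=0$;
- **(R2)** $t$ maps each leaf of the foliation $\ker\partial\bar\partial\Phi$ bijectively onto $\overline{\mathbb D}$.

A number $\tau>0$ is a *regular level* if $\{H>\tau\}$ is open and, for some regular region $V$ and some $\delta>0$, the set $\{|H-\tau|\le\delta\}$ is a nonempty compact subset of $V_1\subset M$.

By a theorem of Ross and Witt Nyström [RW2], **for arbitrary $(M,L,h,Y)$ there is $\Lambda>0$ such that every level in $(0,\Lambda)$ is regular** (see §1.2). Theorem 3 gives a non-perturbative class of examples.

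**Main Theorem.** *Let $\tau$ be a regular level. There is a self-adjoint Toeplitz operator $\hat H_k$, whose principal symbol equals $H$ near $\{H=\tau\}$, such that*

$$\big\|\,\Pi^j_k-\mathbf 1_{[j-\frac12,\infty)}(k\hat H_k)\,\big\|=O(k^{-\infty}),$$

*uniformly for $j/k$ in a neighbourhood of $\tau$. Moreover, if $V$ is any regular region and $f\in C_c^\infty(V_1)$, then $k^{-1}(\Pi_kf\Pi_k)A_k$ is a Toeplitz operator with principal symbol $fH$.*

Toeplitz operators here have complete symbol expansions in powers of $1/k$. The Hamiltonian flow $g^\theta$ of $H$ on $V_1$ is $2\pi$-periodic. In general it does not preserve the complex structure. The theorem says that $e^{i\theta A_k}$ nevertheless quantizes it to all orders.

**Example.** In the Bargmann–Fock model on $\mathbb C$ with $Y=\{0\}$, one has $\Phi=|z/t|^2$, $H=|z|^2$ and $A_k=z\partial_z=k\,\Pi_k|z|^2\Pi_k-1$. For a non-radial weight, $z\partial_z$ still preserves the order of vanishing, but it is no longer self-adjoint.

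### 0.1. Complete expansion across the interface

Put $\operatorname{Erf}(\beta)=(2\pi)^{-1/2}\int_{-\infty}^\beta e^{-u^2/2}du$ and $|\partial f|^2=\sum\varphi^{\bar ba}f_a\overline{f_b}$.

**Theorem 1.** *Let $V$ be a regular region and $K\subset V_1\cap\{H>0\}$ a compact set. Put*

$$\beta=\frac{kH(x)-j}{\sqrt k\,|\partial H(x)|}.$$

*There are polynomials $p_r(x,\beta)$ in $\beta$, of the parity of $r-1$ and smooth in $x$, such that for every $N$*

$$\frac{\Pi^j_k(x)}{\Pi_k(x)}=\operatorname{Erf}(\beta)+e^{-\beta^2/2}\sum_{r=1}^{N-1}k^{-r/2}p_r(x,\beta)+O(k^{-N/2}), \tag{0.2}$$

*uniformly for $x\in K$ and $0\le j\le ck$. If $\lambda=j/k$ is near a regular level and $f\in C^\infty(M)$, then*

$$\int_Mf\,\Pi^j_k(x)\,d\nu\sim\Big(\frac k{2\pi}\Big)^m\sum_{r\ge0}k^{-r}a_r(f,\lambda),\qquad a_0=\int_{H\ge\lambda}f\,dV, \tag{0.3}$$

*with coefficients smooth in $\lambda$.*

### 0.2. A strong Szegő theorem

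Filling $\mathcal F^j_k$ with fermions produces a random configuration $(x_b)$ of $\dim\mathcal F^j_k$ points, with density proportional to $|\det s_a(x_b)|^2$. For real $f\in C^\infty(M)$ put $X_f=\sum_bf(x_b)$. Then

$$\mathbb E\,e^{X_f}=\det\big(\Pi^j_ke^f\Pi^j_k\big|_{\mathcal F_k^j}\big).$$

On $V_1$ write $f=\sum_{l\in\mathbb Z}f_l$, where $f_l\circ g^\theta=e^{il\theta}f_l$. Let $d\mu_\lambda=dV/dH$ be the Liouville measure of $\{H=\lambda\}$, and set

$$\Sigma_\lambda(f)=\frac1{(2\pi)^m}\Big(\int_{H\ge\lambda}|\partial f|^2\,dV+\sum_{l\ge1}l\int_{H=\lambda}|f_l|^2\,d\mu_\lambda\Big).$$

**Theorem 2.** *Let $\tau$ be a regular level. Uniformly for $\lambda=j/k$ near $\tau$, the quantity $\log\mathbb E\,e^{X_f}$ has a complete expansion $\sum_{r\ge0}k^{m-r}b_r(f,\lambda)$, and*

$$\log\mathbb E\,e^{X_f}=\mathbb EX_f+\tfrac12k^{m-1}\Sigma_\lambda(f)+O(k^{m-2}).$$

*If $j/k\to\tau$, then $k^{-(m-1)/2}(X_f-\mathbb EX_f)$ converges in law to a centred Gaussian of variance $\Sigma_\tau(f)$.*

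The second term of $\Sigma_\lambda$ describes a chiral edge mode on each closed orbit in the interface. By polarization and Douglas' formula for the $H^{1/2}$ norm, if $f,f'$ have disjoint supports, then

$$k^{1-m}\iint f(x)f'(y)\,|\Pi^j_k(x,y)|^2\,d\nu\,d\nu\longrightarrow\frac1{(2\pi)^{m+1}}\int_{H=\tau}\int_0^{2\pi}\frac{f(x)f'(g^\theta x)}{|1-e^{i\theta}|^2}\,d\theta\,d\mu_\tau(x).$$

Thus, at this order, long-range correlations occur only between points of the same orbit.

### 0.3. Convex weights on $\mathbb C^m$

Let $Q\in C^\infty(\mathbb C^m,\mathbb R)$ have real Hessian satisfying $C^{-1}\le D^2Q\le C$. Give the space $\mathcal P_n$ of polynomials of degree at most $n$ the inner product of $L^2(e^{-kQ}d^{2m}x)$. Let $Z_{k,n}(Q)$ be the Gram determinant of its monomial basis.

**Theorem 3.** *There is a smooth proper function $G:\mathbb C^m\to[0,\infty)$ whose sublevel sets $\{G\le\lambda\}$, $\lambda>0$, are diffeomorphic to closed balls, and whose Hamiltonian flow for $i\partial\bar\partial Q$ is a circle action, free on $\{G>0\}$. Uniformly for $n/k$ in compact subsets of $(0,\infty)$:*

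1. *Theorems 1 and 2 hold for $\mathcal P_n$ and $f\in C_c^\infty(\mathbb C^m)$. Here $(H,j)$ is replaced by $(-G,-n)$, and $\Pi_k(x)$ by the local Bergman expansion of $Q$.*
2. *The free energy has a complete expansion, with coefficients smooth in $n/k$:*
$$\log\frac{Z_{k,n}(Q)}{Z_{k,n}(|x|^2)}\sim\sum_{r\ge0}k^{m+1-r}F_r(Q,n/k).$$

**Remark.** For bounded $n/k$ these asymptotics depend only on $Q$ in a large ball (§6.3). They therefore extend to every smooth proper $Q$ with positive definite Hessian.

Nothing is claimed at levels that are not regular. Some restriction is to be expected, since disconnected planar droplets already have oscillating, non-Gaussian fluctuations [ACC].

### 0.4. Sketch of the proofs

A function on $V_1$ with only nonnegative Fourier modes extends holomorphically along the leaves. To such a function we attach an explicit differential operator that preserves holomorphic sections on $V$ up to an arbitrarily small power of $k$. A $\bar\partial$ estimate on $\mathcal M$ turns it into a Toeplitz operator that preserves all the $\mathcal F^j_k$ modulo $O(k^{-\infty})$.

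It follows that every Toeplitz operator supported in $V_1$ is the sum of an upper and a lower triangular Toeplitz operator. Hence its block diagonal part is again Toeplitz. Applying this to an operator glued from local Euler vector fields gives the Main Theorem. The same triangular splitting expresses the edge variance as the trace of a commutator.

Several ideas are borrowed. The differential operators are Taylor series versions of Sjöstrand's pseudodifferential operators in the complex domain [Sj], written with the commuting vector fields used by Karabegov [Ka]. The commutator argument is modelled on Widom's proof of the classical strong Szegő theorem [Wi]. Varying the volume form to pass from variances to Laplace transforms follows Berman [Be2]. The discs in Theorem 3 belong to the theory of convex Monge–Ampère foliations and complex interpolation [Le, Se, BCKR].

### 0.5. Comparison to the $S^1$ case

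Suppose that a holomorphic circle action preserves all the data and rotates the normal bundle of $Y$. Then its generator plays the role of $A_k$, and it is a Toeplitz operator by Kostant's formula. In that setting, interface expansions are due to Ross–Singer [RS] and Zelditch–Zhou [ZZ1]. The limiting variance and the central limit theorem are due to Ioos [Io]. These works rely on the weight decomposition of $\mathcal H_k$, which is not available here.

### 0.6. Other approaches and related results

Finski [Fi] proved, for general multiplicative filtrations, that $A_k/k$ is asymptotically Toeplitz to leading order. Since the eigenvalues of $A_k$ are spaced by $1$, a leading order statement does not determine the individual projections.

Berman [Be2] found the limiting variance in every dimension for test functions supported in the bulk, and posed the edge behaviour in higher dimensions as an open problem. Theorems 2 and 3 solve its fluctuation part for the ensembles considered here. Local edge limits for special weights on $\mathbb C^m$ were obtained by Molag [Mo].

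Much more is known when $m=1$. The $H^{1/2}$ term was found by Rider–Virág [RV] and extended to general potentials in [AHM, LS]. Hedenmalm–Wennman [HW] obtained complete expansions of planar orthogonal polynomials for real-analytic weights, and Cronvall–Wennman [CW] proved edge universality by a direct method. Expansions of the planar free energy were predicted in [ZW] and proved for particular families of potentials in, for example, [BKS, BYY].

## 1. Background

From now on we drop the index $k$ from $A_k$, $\Pi^j_k$ and $\mathcal F^j_k$, and we fix a regular region $V$.

### 1.1. Toeplitz operators

We write $S\equiv S'$ if $\|S-S'\|=O(k^{-\infty})$, uniformly in $j$ when $j$ occurs. Since $\dim\mathcal H_k$ and $\Pi_k(x)$ are $O(k^m)$, the same estimate then holds for traces and for kernels.

Put $T_f=\Pi_kf\Pi_k$. A *Toeplitz operator* is a family $T\equiv T_{f(k)}$, where $f(k)\sim\sum k^{-r}f^{(r)}$ in $C^\infty(M)$. Its principal symbol is $\sigma(T)=f^{(0)}$. It is *supported in* a closed set if all the $f^{(r)}$ are. We use the following standard facts [Ch, MM].

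**(T1)** Toeplitz operators are closed under adjoints, asymptotic sums and products. The symbol of a product is given by bidifferential operators, and

$$T_fT_{f'}=T_{ff'}-k^{-1}T_{\sum\varphi^{\bar ba}f_af'_{\bar b}}+O(k^{-2}). \tag{1.1}$$

**(T2)** If $\sigma(S)\neq0$ on $\operatorname{supp}f$, then $T_f\equiv S'S$ for some Toeplitz operator $S'$. If $S$ is self-adjoint and $\chi$ is smooth, then $\chi(S)$ is a Toeplitz operator supported in $\sigma(S)^{-1}(\operatorname{supp}\chi)$.

**(T3)** The Bergman kernel is $O(k^{-\infty})$ off the diagonal, and $\Pi_k(x)\,d\nu$ has a complete expansion $(k/2\pi)^m(1+O(k^{-1}))\,dV$ in powers of $1/k$.

We also use the Hörmander–Demailly estimate [De]. Let $\Theta$ be a possibly singular weight and $\nu'$ a volume form on a weakly pseudoconvex Kähler manifold with Kähler form $\Omega$. If $i\partial\bar\partial\Theta+\operatorname{Ric}\nu'\ge\Omega$, then every $\bar\partial$-closed $(0,1)$-form $\alpha$ can be written as $\bar\partial v$ with

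$$\int|v|^2e^{-\Theta}d\nu'\le\int|\alpha|_\Omega^2e^{-\Theta}d\nu', \tag{1.2}$$

provided the right side is finite.

### 1.2. The leaves

The weight $\Phi$ is harmonic along the leaves. Write $|u|_\Phi=|u|e^{-k\Phi/2}$. For a holomorphic section $u$ of $L^k$, the function $|u|_\Phi$ obeys the maximum principle on each leaf. In particular,

$$\sup_V|t^{-j}s|_\Phi\le Ck^{m/2}\|s\|,\qquad s\in\mathcal F^j. \tag{1.3}$$

The vector field $t\partial_t$ on $M\times\mathbb C^*$ extends holomorphically to $\mathcal M$. The real function $-t\partial_t\Phi$ extends $H$ to $V$, and we still call it $H$. Since $\bar\partial H=-\iota_{t\partial_t}\partial\bar\partial\Phi$, it is constant on the leaves. In a frame pulled back from $M$,

$$H=\eta\cdot\partial_\eta\Phi\quad\text{on }V_0. \tag{1.4}$$

Write the leaf through $x\in V_1$ as $t\mapsto(\gamma_x(t),t)$ for $t\ne0$, and put $g^\theta x=\gamma_x(e^{i\theta})$. Rotation invariance gives $\gamma_{g^\theta x}(t)=\gamma_x(e^{i\theta}t)$. So $g^\theta$ is a circle action, and the leaves conjugate it to scalar multiplication on $V_0\subset N_Y$. By (1.4), it is free on $\{H>0\}$.

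At $t=1$ the equation of the leaves reads $\sum_a\varphi_{a\bar b}\,\gamma_x'(1)^a=H_{\bar b}$. Hence the generator $\xi_H$ of $g^\theta$ satisfies $\iota_{\xi_H}\omega=-dH$. A subset of $V_1$, or a function on it, is called *invariant* if it is invariant under $g^\theta$.

**Lemma 1.1.** *Suppose that a rotation invariant competitor $\Psi$ satisfies (R1) and (R2) on a rotation invariant open set $V'$, with boundary value $\varphi$. Then $\Phi=\Psi$ on $V'$.*

*Proof.* If $\Psi'$ is another competitor, then $\Psi'-\Psi$ is subharmonic on each leaf, with nonpositive boundary values. ∎

We can now explain why small levels are regular. Ross and Witt Nyström [RW2, §§1.2–1.5] prove the following. There is $\Lambda>0$ such that, for each $\lambda<\Lambda$, there are $\Psi$ and $V'$ as in Lemma 1.1 for which the initial slope of $\Psi$ maps $V'_1$ properly onto $[0,\lambda)$. Moreover $M\setminus V_1'=\{\psi=\varphi\}$, where $\psi\le\varphi$ is the largest psh weight with Lelong number at least $\lambda$ along $Y$.

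Since $\psi-\lambda\log|t|^2$ is a competitor, $H\ge\lambda$ off $V_1'$. So every $\tau\in(0,\lambda)$ is a regular level.

### 1.3. Away from the interface

The next lemma is essentially known [Be1, RS].

**Lemma 1.2.** *Let $0<\lambda'<\lambda$.*

1. *If $\operatorname{supp}f\subset\{H<\lambda\}$, then $T_f\Pi^j\equiv0$ for $j\ge\lambda k$.*
2. *If $\operatorname{supp}f$ lies in the interior of $\{H\ge\lambda\}$, then $(1-\Pi^j)T_f\equiv0$ for $j\le\lambda'k$.*
3. *$H=0$ on $Y$.*

*Proof.* Put $\varphi_\lambda=\inf_t(\Phi+\lambda\log|t|^2)$. By Kiselman's minimum principle, it is psh or identically $-\infty$. We have $\varphi_\lambda\le\varphi$, and by convexity equality holds exactly on $\{H\ge\lambda\}$.

If $s\in\mathcal F^j$ and $\sup|s|_{h^k}=1$, then $k^{-1}\log|t^{-j}s|^2$ is a competitor. For $j\ge\lambda k$ this gives $|s|^2_{h^k}\le e^{-k(\varphi-\varphi_\lambda)}$. The function $\varphi-\varphi_\lambda$ is lower semicontinuous and positive on $\operatorname{supp}f$, which proves (1).

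For $(y,\eta)$ in a small open set $O\Subset V_0$ and $t$ small,

$$\varphi_\lambda(y,t\eta)\le\lambda\log|t|^2+C. \tag{1.5}$$

Thus $\varphi_\lambda=-\infty$ on an open subset of $Y$, hence on all of $Y$. This proves (3).

For (2), take $\epsilon>0$ with $(1-\epsilon)\lambda>\lambda'$ and put $\psi=(1-\epsilon)\varphi_\lambda+\epsilon\varphi$. Let $s=T_fs_0$ with $\|s_0\|=1$. Let $\chi$ be supported in $\{H\ge\lambda\}$ and equal to $1$ near $\operatorname{supp}f$. By (T3), $(1-\chi)s$ and $s\,\bar\partial\chi$ are $O(k^{-\infty})$.

We have $\psi\le\varphi$, with equality on $\operatorname{supp}\chi$. So (1.2), with weight $k\psi$, corrects $\chi s$ to a holomorphic section $s'$ with $\|s'-s\|=O(k^{-\infty})$ and $\int|s'|^2e^{-k\psi}d\nu<\infty$. Integrate over $\{(y,t\eta):(y,\eta)\in O\}$ and let $t\to0$. By (1.5), $\operatorname{ord}_Ys'+q\ge(1-\epsilon)\lambda k$. Hence $s'\in\mathcal F^j$ for large $k$. ∎

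### 1.4. Parameters

We shall let $\varphi$, $\nu$ and $\Phi|_V$ depend smoothly on a parameter in a compact interval. Locally in the parameter, all charts and symbols below can be chosen smoothly, and all estimates are uniform. Indeed, outside $V$ we use only (0.1), plurisubharmonicity, and a lower bound for $\varphi-\varphi_\lambda$. The last is stable, because $\varphi_\lambda$ changes by at most the sup norm of the change in $\varphi$.

## 2. Toeplitz operators that preserve the order of vanishing

On $V$, "holomorphic" means smooth up to $|t|=1$ and holomorphic for $|t|<1$.

### 2.1. A $\bar\partial$ estimate on the total space

For a smooth section $v$ of $L^k$ with compact support in $V$, put

$$v_{[j]}=\frac1{2\pi}\int_0^{2\pi}e^{ij\theta}v(\cdot,e^{i\theta})\,d\theta\in C^\infty(M,L^k).$$

**Lemma 2.1.** *If $v$ is supported in a fixed compact subset of $V$, then for all $j\ge0$ and large $k$,*

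$$\operatorname{dist}_{L^2}(v_{[j]},\mathcal F^j)\le C\sqrt k\,\sup|\bar\partial v|_\Phi.$$

*Proof.* Blow up $M\times\mathbb P^1$ along $Y\times\{0\}$, and let the section $\varsigma$ define the exceptional divisor. Then $\mathcal M$ is the open set where $t$ is finite and $t/\varsigma\neq0$. For a suitable norm $|\varsigma|$ and small $\epsilon>0$, the curvature of

$$\Phi_+=\varphi+\log(1+|t|^2)+\epsilon\log\big(|\varsigma|^2/|t|^2\big)$$

on $M\times\mathbb C^*$ is the restriction of a Kähler form $\Omega$ on the blow-up. The weight $\Phi_+$ is smooth on $\mathcal M$. Choose $k_0$ with $k_0\Omega+\operatorname{Ric}\nu\ge\Omega$, and set

$$\Theta=(k-k_0)\Phi+k_0\Phi_++q\log|t|^2.$$

The measure $|t|^{-2q}d\nu\,d^2t$ is a smooth volume form on $\mathcal M$. So on compact subsets of $V$, the measure $e^{-\Theta}d\nu\,d^2t$ is comparable to $e^{-k\Phi}$ times a smooth volume form, uniformly in $k$. Put $\varepsilon=\sup|\bar\partial v|_\Phi$. By (1.2) on $M\times\mathbb D^*$, there is $v'$ with

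$$\bar\partial v'=\bar\partial v,\qquad\int|v'|^2e^{-\Theta}d\nu\,d^2t\le C\varepsilon^2.$$

The section $v-v'$ is holomorphic and locally square integrable near $V_0$, so it extends across $V_0$. Expand it as $\sum_it^{-i}s_i$ with $s_i\in\mathcal H_k$. Averaging over rotations shows that each term extends across $V_0$. Hence $s_j\in\mathcal F^j$.

By (0.1), $\Theta\le k\varphi+C$ and $k\Phi\le k\varphi+C$ when $1-1/k\le|t|\le1$. Thus, for some radius $\rho$ in this range,

$$\Big\|\frac1{2\pi i}\oint_{|t|=\rho}t^{j-1}v\,dt-s_j\Big\|=\Big\|\frac1{2\pi i}\oint_{|t|=\rho}t^{j-1}v'\,dt\Big\|\le C\sqrt k\,\varepsilon.$$

By Stokes' theorem, the first contour integral differs from $v_{[j]}$ by $\pi^{-1}\int_{\rho<|t|<1}t^{j-1}\partial_{\bar t}v\,d^2t$. This has norm $O(\varepsilon)$. ∎

### 2.2. Almost holomorphic differential operators

By [Fo, Theorem 1.2], a continuous section of a holomorphic submersion over $\overline{\mathbb D}$, holomorphic over $\mathbb D$, has a Stein neighbourhood that is fibrewise biholomorphic to an open set with convex fibres in a vector bundle. Apply this to a leaf. Over a slightly larger disc the vector bundle is trivial and the neighbourhood is contractible, so $L$ is trivial on it. Subtracting the leaf, we obtain holomorphic coordinates $(w,t)\in\mathbb B\times\overline{\mathbb D}$ and a holomorphic frame of $L$ near the leaf in $V$. Here $\mathbb B\subset\mathbb C^m$ is a ball.

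In such a chart put $\zeta_a=\partial\Phi/\partial w_a$. By (R1), the forms $\bar\partial\zeta_1,\dots,\bar\partial\zeta_m,d\bar t$ are a basis of the $(0,1)$-forms. Let $Z_1,\dots,Z_m,W$ be the dual $(0,1)$ vector fields. They commute, because their brackets are of type $(0,1)$ and annihilate $\zeta$ and $\bar t$.

A $(0,1)$ vector tangent to a leaf annihilates every $\zeta_a$, so it is a multiple of $W$. Hence $WF=0$ means that $F$ is holomorphic along the leaves.

For a holomorphic section $u$ of $L^k$ and a multi-index $\alpha$, define

$$u_\alpha=\big[(k^{-1}\partial_w-\zeta')^\alpha u\big]_{\zeta'=\zeta(w,t)},\qquad D^N_Fu=\sum_{|\alpha|\le N}\frac1{\alpha!}(Z^\alpha F)\,u_\alpha.$$

The vector $\zeta'$ is held constant during differentiation. The operator $D_F^N$ differentiates $u$ only along the fibres.

**Lemma 2.2.** *Let $F$ be smooth and compactly supported in the chart, with $WF=0$. Let $u$ be holomorphic on a fixed neighbourhood $O$ of $\operatorname{supp}F$. Then on $\operatorname{supp}F$,*

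$$|u_\alpha|_\Phi\le C_\alpha k^{-|\alpha|/2}\sup_O|u|_\Phi,\qquad|\bar\partial D^N_Fu|_\Phi\le C_Nk^{-N/2}\sup_O|u|_\Phi.$$

*Proof.* Fix $t$ and $w_0$. Then $u_\alpha(w_0)$ is the value at $w_0$ of $k^{-|\alpha|}\partial_w^\alpha\big(u(w)e^{-k\zeta(w_0)\cdot(w-w_0)}\big)$. Also

$$\Phi(w)=\Phi(w_0)+2\operatorname{Re}\zeta(w_0)\cdot(w-w_0)+O(|w-w_0|^2).$$

Cauchy's inequalities on a polydisc of radius $k^{-1/2}$ give the first bound.

Each $u_\alpha$ is a polynomial in $\zeta$ with holomorphic coefficients. So $Wu_\alpha=0$ and $Z_au_\alpha=-\alpha_au_{\alpha-1_a}$. Since the fields commute, $WD^N_Fu=0$. The sum for $Z_aD^N_Fu$ telescopes to

$$Z_aD^N_Fu=\sum_{|\alpha|=N}\frac1{\alpha!}(Z_aZ^\alpha F)\,u_\alpha.$$

The second bound follows. ∎

For $|t|=1$, the restriction $D^N_{F,t}$ of $D^N_F$ to the fibre is a differential operator on $M$.

**Lemma 2.3.** *Let $|t|=1$, and let $s,s'$ be holomorphic near $\operatorname{supp}F(\cdot,t)$. Then*

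$$\langle D^N_{F,t}s,s'\rangle=\langle F^Ns,s'\rangle,$$

*where $F^N$ is a polynomial in $1/k$, independent of $s,s'$, with constant term $F$. Its coefficients are smooth in $(x,t)$ and supported in $\operatorname{supp}F$. The coefficient of $k^{-r}$ is independent of $N$ once $N\ge2r$.*

*Proof.* Put $\nabla_a=k^{-1}\partial_{w_a}-\zeta_a$. The chain rule gives

$$s_{\alpha+1_a}=\nabla_as_\alpha+k^{-1}\sum_b\alpha_b(\partial_{w_a}\zeta_b)\,s_{\alpha-1_b}.$$

For any smooth $v$ we have $(\nabla_av)\,\overline{s'}e^{-k\varphi}=k^{-1}\partial_{w_a}(v\,\overline{s'}e^{-k\varphi})$. So in an integral $\langle b\,s_\alpha,s'\rangle$ with $b$ compactly supported, integration by parts lowers $|\alpha|$ by one or two and produces a factor $1/k$. Repeating this gives $\langle b's,s'\rangle$, where $b'$ is a polynomial in $1/k$ divisible by $k^{-\lceil|\alpha|/2\rceil}$. ∎

### 2.3. Triangular Toeplitz operators

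For $p=0,1$, let $\mathcal U_p$ be the space of Toeplitz operators $T$ such that

$$(1-\Pi^{j+p})\,T\,\Pi^j\equiv0\quad\text{uniformly in }j\ge0.$$

Both spaces are closed under asymptotic sums, and $\mathcal U_1\subset\mathcal U_0$.

**Proposition 2.4.** *Let $K\subset V_1$ be compact and invariant.*

1. *Let $f$ be smooth and supported in $K$, with $f_l=0$ for $l<p$. Then some $T\in\mathcal U_p$ supported in $K$ has $\sigma(T)=f$.*
2. *Let $\chi$ be smooth, invariant and supported in $K$. There are Toeplitz operators $R,B$ supported in $K$ such that $\sigma(R)=\chi$, the zeroth Fourier mode of $\sigma(B)$ is $\chi H$, and*
$$(1-\Pi^{j+1})\big(B-\tfrac jkR\big)\Pi^j\equiv0.$$

*Proof.* Cover $K$ by finitely many open sets $O_i\Subset V_1$ such that the leaves through $\overline{O_i}$ stay in one chart. Choose $\rho_i\in C_c^\infty(O_i)$ with $\sum\rho_i=1$ on $K$. Extend the $\rho_i$ and $\chi$ to be constant along the leaves. Throughout, $s\in\mathcal F^j$ has norm one and $u=t^{-j}s$.

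(1) Define $F(\gamma_x(t),t)=\sum_{l\ge p}f_l(x)t^l$. Then $F=t^pF'$, where $F'$ is smooth on $V$ and holomorphic along the leaves. Also $F(x,e^{i\theta})=f(x)$ for all $\theta$. Using the $i$-th chart for the $i$-th term, set

$$T^Ns=\Pi_k\sum_i\frac1{2\pi}\int_0^{2\pi}D^N_{\rho_iF,\,e^{i\theta}}s\,d\theta=\Pi_k\sum_i\big(D^N_{\rho_iF'}u\big)_{[j+p]}. \tag{2.1}$$

The first expression defines an operator independent of $j$. By Lemma 2.3, there is a Toeplitz operator $T$ supported in $K$, with $\sigma(T)=f$, such that $\|T-T^N\|=O(k^{-N/2})$ for every $N$.

The second expression, with (1.3) and Lemmas 2.1 and 2.2, gives

$$\operatorname{dist}(T^Ns,\mathcal F^{j+p})\le C_Nk^{(m+1-N)/2}.$$

Since $N$ is arbitrary, $T\in\mathcal U_p$.

(2) The restriction of $u$ to $N_Y$ is homogeneous of degree $j$ on the fibres of $N_Y\to Y$. In the $i$-th chart and frame, Euler's identity takes the form

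$$\mathcal E_iu=\tfrac jku\ \text{ at }t=0,\qquad\mathcal E_i=k^{-1}\sum_ae_a(w)\partial_{w_a}+e_0(w).$$

The coefficients are holomorphic and independent of $j$ and $k$. Let $\mathcal E_i$ act on every fibre by the same formula, and put $H_i=\sum_ae_a\zeta_a+e_0$. Then

$$WH_i=0,\qquad\mathcal E_iu=H_iu+\sum_ae_au_{1_a}.$$

At $t=0$ the function $H_i$ is unchanged by changes of coordinates and frame, so it equals $H$ there by (1.4).

The section $u^{(i)}=t^{-1}(\mathcal E_i-j/k)u$ is holomorphic in the chart. On the boundaries of the leaves through $O_i$ we have $|u^{(i)}|_\Phi\le Ck^{m/2}$, by (1.3), Lemma 2.2 and $j\le ck$. The maximum principle extends this bound to those leaves. Moreover,

$$\big(D^N_{\rho_i\chi}\mathcal E_iu\big)_{[j]}-\tfrac jk\big(D^N_{\rho_i\chi}u\big)_{[j]}=\big(D^N_{\rho_i\chi}u^{(i)}\big)_{[j+1]}.$$

By Lemmas 2.1 and 2.2, the right side is within $C_Nk^{(m+1-N)/2}$ of $\mathcal F^{j+1}$.

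Define $R$ and $B$ as in (2.1), from the operators $D^N_{\rho_i\chi}$ and $D^N_{\rho_i\chi}\mathcal E_i$ respectively. To see that $B$ is Toeplitz, apply Lemma 2.3 to the holomorphic section $\mathcal E_is$ and integrate by parts once more. This also gives

$$\sigma(B)(x)=\frac1{2\pi}\int_0^{2\pi}\sum_i(\rho_i\chi H_i)(x,e^{i\theta})\,d\theta.$$

The function $\sum_i\rho_i\chi H_i$ is holomorphic along the leaves and equals the invariant function $\chi H$ on $V_0$. The same holds for its average over rotations, whose boundary value is $\sigma(B)$. By the mean value property on each leaf, the zeroth mode of $\sigma(B)$ is $\chi H$. ∎

## 3. Proof of the Main Theorem

Let $P_j=\Pi^j-\Pi^{j+1}$, and let $\Delta(T)=\sum_jP_jTP_j$ be the block diagonal part of $T$. It commutes exactly with $A$. There are $O(k)$ nonzero blocks. Therefore $\Delta(T)\equiv0$ if $T\in\mathcal U_1$, and $\Delta(T)\equiv T$ if both $T$ and $T^*$ lie in $\mathcal U_0$.

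**Lemma 3.1.** *Let $T$ be a Toeplitz operator supported in a compact invariant set $K\subset V_1$, with $\sigma(T)=f$.*

1. *$T\equiv T'+T''^*$, where $T'\in\mathcal U_0$ and $T''\in\mathcal U_1$ are supported in $K$, and $\sigma(T')=\sum_{l\ge0}f_l$.*
2. *$\Delta(T)$ is a Toeplitz operator supported in $K$, with principal symbol $f_0$.*

*Proof.* Apply Proposition 2.4(1) to $\sum_{l\ge0}f_l$ and to the conjugate of $\sum_{l<0}f_l$. This gives (1) up to an error $k^{-1}T_1$, where $T_1$ is Toeplitz and supported in $K$. Iterating and summing asymptotically proves (1).

Now apply (1) to $T'^*$, obtaining $T'^*\equiv S'+S''^*$ with $\sigma(S'')=\sum_{l>0}f_l$. The operator $T'-S''\equiv S'^*$ and its adjoint both lie in $\mathcal U_0$. Hence

$$\Delta(T)\equiv\Delta(T')\equiv\Delta(T'-S'')\equiv T'-S''.\qquad∎$$

**Proposition 3.2.** *Let $K\subset V_1$ be compact and invariant, and let $\tilde H\in C^\infty(M,\mathbb R)$ equal $H$ near $K$. There is a self-adjoint Toeplitz operator $\hat H_k$ with principal symbol $\tilde H$ and the following property. Put $E^j=\mathbf 1_{[j-\frac12,\infty)}(k\hat H_k)$. For every smooth $f$ supported in a small neighbourhood of $K$,*

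$$T_fA\equiv kT_f\hat H_k,\qquad T_f\Pi^j\equiv T_fE^j,\qquad T_fe^{i\theta A}\equiv T_fe^{i\theta k\hat H_k}, \tag{3.1}$$

*uniformly in $j$ and in $|\theta|\le\pi$.*

*Proof.* Choose real invariant cutoffs $\chi,\chi_1,\chi_2\in C_c^\infty(V_1)$, each equal to $1$ near the support of the next. Require also that $\chi_2=1$ near $K$ and that $\tilde H=H$ on $\operatorname{supp}\chi$. Take $R$ and $B$ from Proposition 2.4(2). Then $P_jBP_j\equiv\frac jkP_jRP_j$, so

$$\Delta(B)\equiv\Delta(R)\,A/k.$$

By Lemma 3.1, $\Delta(R)$ and $\Delta(B)$ are Toeplitz operators with principal symbols $\chi$ and $\chi H$. By (T2), $T_{\chi_1}A/k$ is then Toeplitz, with principal symbol $\chi_1H$. Define

$$\hat H_k=k^{-1}T_{\chi_1}AT_{\chi_1}+T_{(1-\chi_1^2)\tilde H}.$$

This is a self-adjoint Toeplitz operator with principal symbol $\tilde H$.

The operator $S=\Delta(T_{\chi_2})$ is Toeplitz, is supported in $\operatorname{supp}\chi_2$, and commutes with $A$. Consequently

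$$S\,k\hat H_k\equiv SAT_{\chi_1}=AST_{\chi_1}\equiv AS=SA. \tag{3.2}$$

Duhamel's formula gives $Se^{i\theta k\hat H_k}\equiv e^{i\theta A}S=Se^{i\theta A}$.

Let $v,v'$ be unit eigenvectors of $k\hat H_k$ and $A$, with eigenvalues $\mu\in\mathbb R$ and $\mu'\in\mathbb Z$. By (3.2), $(\mu-\mu')\langle Sv,v'\rangle=O(k^{-\infty})$. If exactly one of $\mu,\mu'$ lies in $[j-\frac12,\infty)$, then $|\mu-\mu'|\ge\frac12$. Summing over eigenbases, we get

$$\Pi^jS(1-E^j)\equiv0\equiv(1-\Pi^j)SE^j.$$

Thus $SE^j\equiv\Pi^jS=S\Pi^j$. Finally, $T_f\equiv S'S$ by (T2) whenever $\chi_2=1$ on $\operatorname{supp}f$. This gives (3.1). ∎

The last assertion of the Main Theorem follows from the first relation in (3.1).

Now let $\tau$ be a regular level, with $\delta$ as in the definition. Apply Proposition 3.2 with $K=\{|H-\tau|\le\delta/2\}$ and $\tilde H=\vartheta(H)$. Here $\vartheta$ is smooth and nondecreasing, equals the identity near $[\tau-\delta/2,\tau+\delta/2]$, and has derivative supported in $(\tau-\delta,\tau+\delta)$. The function $\tilde H$ is smooth on $M$, because $\{H>\tau\}$ is open by hypothesis and $\{H<\tau\}$ is open by upper semicontinuity.

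Choose a smooth partition of unity

$$1=\rho_-+\rho_0+\rho_+, \tag{3.3}$$

with $\rho_0$ invariant and supported near $K$, and with $\rho_\pm$ supported in $\{\pm(H-\tau)>\delta/2\}$. For $|j/k-\tau|\le\delta/4$, Lemma 1.2 and (T2) give

$$T_{\rho_-}\Pi^j\equiv0\equiv T_{\rho_-}E^j,\qquad T_{\rho_+}(1-\Pi^j)\equiv0\equiv T_{\rho_+}(1-E^j).$$

Together with (3.1) for $f=\rho_0$, this yields $\Pi^j\equiv E^j$. ∎

## 4. The propagator: proof of Theorem 1

We may assume that $K$ is invariant. For $x\in K$, let $J$ be an integer-valued random variable with $\mathbb P(J\ge j)=\Pi^j(x)/\Pi_k(x)$. By (3.1) and (T3), its characteristic function is

$$\phi(\theta)=\frac{e^{i\theta A}(x,x)}{\Pi_k(x)}=\frac{e^{i\theta k\hat H_k}(x,x)}{\Pi_k(x)}+O(k^{-\infty}),\qquad|\theta|\le\pi.$$

We use the known structure of Toeplitz propagators [CL, Theorem 1.1 and §§2, 4]. Uniformly for bounded $\theta$, the kernel of $e^{i\theta k\hat H_k}$ equals $k^m\Gamma^k\sum_rk^{-r}\alpha_r+O(k^{-\infty})$. The sections $\Gamma$ and $\alpha_r$ are smooth in $(\theta,x,y)$. The section $\Gamma$ is determined by the principal symbol, has norm $1$ on the graph of the Hamiltonian flow, and has norm less than $1$ off it.

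The circle acts freely on $K$. Hence $\phi=O(k^{-\infty})$ for $\epsilon\le|\theta|\le\pi$. For $|\theta|\le\epsilon$,

$$\phi(\theta)=e^{k\psi(\theta,x)}b(\theta,x,k)+O(k^{-\infty}),\qquad b\sim\sum_rk^{-r}b^{(r)},\qquad b(0,x,k)\sim1.$$

The second order expansion of the phase is computed in [ZZ2, §5.2]:

$$\psi=i\theta H-\tfrac12\theta^2|\partial H|^2+O(\theta^3).$$

Integrating the Dirichlet kernel gives the exact inversion formula

$$\mathbb P(J\ge j)=\frac12+\frac1{2\pi}\int_{-\pi}^\pi\frac{\operatorname{Im}\big(e^{-i(j-\frac12)\theta}\phi(\theta)\big)}{2\sin(\theta/2)}\,d\theta.$$

The integrand is $O(k)$, so the range $|\theta|\le k^{-N-1}$ contributes $O(k^{-N})$. The range $|\theta|\ge k^{-2/5}$ contributes $O(k^{-\infty})$. In the remaining range, put $\theta=u/(\sqrt k\,|\partial H|)$. Taylor's formula gives

$$\frac{e^{-i(j-\frac12)\theta}e^{k\psi}b}{2\sin(\theta/2)}\,d\theta=e^{iu\beta-u^2/2}\Big(1+\sum_{r=1}^Nk^{-r/2}q_r(x,u)+O\big(k^{-(N+1)/2}(1+|u|)^{C_N}\big)\Big)\frac{du}u.$$

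Each $q_r$ is a polynomial that vanishes at $u=0$. It has the parity of $r$, since $\theta$ and $k$ are unchanged when $u$ and $\sqrt k$ both change sign.

The remainder contributes $O(k^{-(N+1)/2}\log k)$. In the other terms we may integrate over all of $\mathbb R$. The leading term, together with the constant $\frac12$, gives $\operatorname{Erf}(\beta)$. The $r$-th term is the imaginary part of the Fourier transform of $u^{-1}q_re^{-u^2/2}$. It has the form $p_r(x,\beta)e^{-\beta^2/2}$, with $p_r$ of the parity of $r-1$. This proves (0.2).

For (0.3), split $f$ by (3.3). Lemma 1.2 and (T3) handle $\rho_\pm f$. For $\rho_0f$, use (0.2) and put

$$\mathsf e_0=\operatorname{Erf}(\beta)-\mathbf 1_{\beta\ge0},\qquad\mathsf e_r=p_re^{-\beta^2/2}\quad(r\ge1).$$

The indicator function contributes $\int_{H\ge\lambda}\rho_0f\,\Pi_k(x)\,d\nu$, which has an expansion by (T3).

Each $\mathsf e_r$ decays rapidly in $\beta$ and has the parity of $r-1$. Take $(H-\lambda)/|\partial H|=\beta/\sqrt k$ as a coordinate transverse to $\{H=\lambda\}$, and expand all smooth factors in it. The term of degree $i$ contributes a multiple of $k^{-(r+i+1)/2}\int\beta^i\mathsf e_r\,d\beta$, which vanishes unless $r+i$ is odd. So only integer powers of $k$ occur, and their coefficients are smooth in $\lambda$. ∎

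## 5. A commutator trace: proof of Theorem 2

The variance formula for a determinantal process can be written

$$\operatorname{Var}X_f=\operatorname{Tr}\Pi^j(T_{f^2}-T_f^2)+\big\|(1-\Pi^j)T_f\Pi^j\big\|^2_{HS}. \tag{5.1}$$

By (1.1) and (0.3), the first term equals

$$\frac{k^{m-1}}{(2\pi)^m}\int_{H\ge\lambda}|\partial f|^2\,dV+O(k^{m-2}).$$

In the second term we may replace $f$ by $\rho_0f$, by Lemma 1.2. Lemma 3.1 gives $T_{\rho_0f}\equiv T'+T^*$, where $T',T\in\mathcal U_0$ and

$$F:=\sigma(T)=\rho_0\sum_{l\ge1}f_l.$$

The operator $T'$ contributes $O(k^{-\infty})$. Since $\Pi^jT\Pi^j\equiv T\Pi^j$,

$$\big\|(1-\Pi^j)T^*\Pi^j\big\|_{HS}^2=\operatorname{Tr}\Pi^jTT^*-\operatorname{Tr}\Pi^jT\Pi^jT^*=\operatorname{Tr}\Pi^j[T,T^*]+O(k^{-\infty}).$$

By (1.1) and (0.3), this equals

$$\frac{k^{m-1}}{(2\pi)^m}\int_{H\ge\lambda}\big(|\partial\bar F|^2-|\partial F|^2\big)\,dV+O(k^{m-2}).$$

The integrand is the exact form $-d(iF\,d\bar F)\wedge\omega^{m-1}/(m-1)!$. Since $\iota_{\xi_H}\omega=-dH$, every one-form $\alpha$ satisfies

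$$dH\wedge\alpha\wedge\frac{\omega^{m-1}}{(m-1)!}=\alpha(\xi_H)\,dV.$$

By Stokes' theorem, the integral is therefore

$$\int_{H=\lambda}iF\,\overline{\xi_HF}\,d\mu_\lambda=\sum_{l\ge1}l\int_{H=\lambda}|f_l|^2\,d\mu_\lambda.$$

We have proved that

$$\operatorname{Var}X_f=k^{m-1}\Sigma_\lambda(f)+O(k^{m-2}). \tag{5.2}$$

For real $s$, put $\mathcal L(s)=\log\mathbb E\,e^{sX_f}$. Then $\mathcal L'(s)$ and $\mathcal L''(s)$ are the mean and variance of $X_f$ for the volume form $e^{sf}\nu$. The ray $\Phi$ and the form $\Sigma_\lambda$ do not depend on the volume form. By §1.4, (0.3) and (5.2) hold uniformly for bounded $s$.

Integrating (0.3) over $0\le s\le1$ gives the complete expansion. Integrating (5.2) twice gives

$$\mathcal L(s)-s\,\mathbb EX_f=\tfrac12s^2\big(k^{m-1}\Sigma_\lambda(f)+O(k^{m-2})\big).$$

Taking $s=1$ gives the Szegő formula. Replacing $s$ by $sk^{-(m-1)/2}$ gives convergence of the Laplace transforms, and hence the central limit theorem. ∎

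## 6. Extremal discs: proof of Theorem 3

After a translation and the addition of a constant, $Q\ge Q(0)=0$. Let $\mathbb T$ be the unit circle, and let $\mathbf H^2$ be the Hardy space of $\mathbb C^m$-valued functions. A dot denotes the complex bilinear pairing.

### 6.1. The discs

For $a\in\mathbb C^m$, minimize $\int_{\mathbb T}Q(w(t)/t)\,|dt|$ over all $w\in\mathbf H^2$ with $w(0)=a$. The functional is continuous and uniformly convex, so it has a unique minimizer $w_a$. The Euler–Lagrange equation says that

$$\zeta_a(t):=t^{-1}\,\partial Q\big(w_a(t)/t\big)\in\mathbf H^2.$$

By uniqueness, $w_0=\zeta_0=0$ and

$$w_{e^{i\theta}a}(t)=e^{i\theta}w_a(e^{-i\theta}t). \tag{6.1}$$

The Hessian bounds give $\kappa>0$ such that on $\mathbb T$,

$$\operatorname{Re}\,(w_a-w_b)\cdot(\zeta_a-\zeta_b)\ge\kappa\big(|w_a-w_b|^2+|\zeta_a-\zeta_b|^2\big). \tag{6.2}$$

The left side equals its Poisson integral, and the right side is at most its Poisson integral. So (6.2) also holds in $\mathbb D$.

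At $t=0$ it gives $|\zeta_a(0)-\zeta_b(0)|\le|a-b|/\kappa$. Integrating (6.2) over $\mathbb T$ then gives $\|w_a-w_b\|_{L^2}\le C|a-b|$. By (6.1), it follows that $w_a\in W^{1,2}(\mathbb T)$.

*Smoothness.* Let $P$ be the projection onto $\mathbf H^2$. The Euler–Lagrange equation is $P\nabla Q(a/t+v)=0$, and its left side is a smooth map of $(a,v)\in\mathbb C^m\times(\mathbf H^2\cap W^{1,2})$. The linearization in $v$ is $v\mapsto P(\mathsf Bv)$, where $\mathsf B=D^2Q(w_a/t)\in W^{1,2}$ is uniformly positive. Pairing $P\mathsf Bv$ with $v$, and its angular derivative with $v'$, gives

$$\|v\|_2\le C\|P\mathsf Bv\|_2,\qquad\|v'\|_2\le C\big(\|(P\mathsf Bv)'\|_2+\|\mathsf B'\|_2\|v\|_\infty\big).$$

Since $\|v\|_\infty\le\epsilon\|v'\|_2+C_\epsilon\|v\|_2$, we obtain $\|v\|_{W^{1,2}}\le C\|P\mathsf Bv\|_{W^{1,2}}$. This estimate is uniform along the segment from the identity to $\mathsf B$, so the linearization is invertible by the method of continuity.

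By the implicit function theorem, $a\mapsto w_a(1)$ is smooth. By (6.1), $w_a(t)$ and $\zeta_a(t)$ are smooth on $\mathbb C^m\times\mathbb T$, and hence on $\mathbb C^m\times\overline{\mathbb D}$. They also depend smoothly on any parameters in $Q$.

*The discs foliate.* For $a\ne b$, the left side of (6.2) is a nonnegative harmonic function that is positive at $0$. If $w_a(t_0)=w_b(t_0)$, then (6.2) forces $\zeta_a(t_0)=\zeta_b(t_0)$, so this function vanishes to second order at $t_0$. That contradicts the minimum principle if $|t_0|<1$, and Hopf's lemma if $|t_0|=1$.

The same argument applies to derivatives in $a$. So $a\mapsto w_a(t)$ is an injective local diffeomorphism for every $|t|\le1$. For $|t|<1$, Harnack's inequality and (6.2) with $b=0$ give $|w_a(t)|\ge c_t|a|$. Hence the map is a diffeomorphism of $\mathbb C^m$. Surjectivity for $|t|=1$ is proved below.

### 6.2. The potential

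Let $h_a$ be the harmonic extension of $Q(w_a/t)$, and define $U(w_a(t),t)=h_a(t)$. This function is smooth, harmonic on each disc, and invariant under $(w,t)\mapsto(e^{i\theta}w,e^{i\theta}t)$. Consider the pluriharmonic functions

$$\ell_a(w,t)=h_a(t)+2\operatorname{Re}\zeta_a(t)\cdot\big(w-w_a(t)\big).$$

By convexity, $\ell_a\le Q(w/t)$ on $|t|=1$. The maximum principle on each disc gives $\ell_a\le U$, with equality on the disc $w_a$. Thus $U=\sup_a\ell_a$ is psh, and $\partial_wU=\zeta_a$ along $w_a$. By (6.2), $U$ is uniformly convex in $w$. So $U$ satisfies (R1) and (R2), and the discs are its leaves.

Put $G=w\cdot\partial_wU+t\partial_tU$. As in §1.2, it is real and constant on the leaves. On the leaf $w_a$ it equals $\operatorname{Re}a\cdot\partial_wU(a,0)$. This is at least $\kappa|a|^2$, and it has positive radial derivative for $a\neq0$.

We now show that $a\mapsto w_a(1)$ is proper. Let $x=w_a(1)$ and $p=\partial Q(x)$. The Legendre transform $Q^*(p')=\sup_{x'}(2\operatorname{Re}p'\cdot x'-Q(x'))$ is smooth. Let $h^*$ be the harmonic extension of $t\mapsto Q^*(tp)$, and put $\ell=2\operatorname{Re}p\cdot w-h^*(t)$. As before, $\ell\le U$, with equality at $(x,1)$. Hence

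$$2\kappa|a|^2\le2G(x,1)=\frac d{d\rho}U(\rho x,\rho)\Big|_{\rho=1}\le\frac d{d\rho}\ell(\rho x,\rho)\Big|_{\rho=1}.$$

The right side is locally bounded in $x$. So $a\mapsto w_a(1)$ is proper, and hence a diffeomorphism of $\mathbb C^m$.

The function $G(\cdot,1)$ therefore has the geometric properties stated in Theorem 3. Its sublevel sets are the images of smooth star-shaped domains, and by §1.2 its flow is conjugate to rotation of $a$.

### 6.3. Compactification

Suppose $n/k\le\lambda_0$. Choose $R\ge2$ so large that the leaves with $G\le\lambda_0+1$ lie in $\{|w|<R\}$, and that

$$Q(x)\ge(\lambda_0+1)\log|x|^2+\max_{|x'|\le2}Q(x')\qquad\text{for }|x|\ge R. \tag{6.3}$$

For a large integer $d\ge2(\lambda_0+1)$ and a suitable constant $C$, the function $U'=d\log(|t|^2+|w|^2)-C$ satisfies

$$U'<U-1\ \text{ for }|w|\le R,\qquad U'>U+1\ \text{ for }2R\le|w|\le3R.$$

Let $\tilde U$ be a regularized maximum of $U$ and $U'$ for $|w|\le3R$, and let $\tilde U=U'$ elsewhere. Then $\varphi=\tilde U(\cdot,1)$ is a smooth, strictly psh weight on $L=\mathcal O(d)\to\mathbb P^m$. It equals $Q$ for $|x|\le R$ and satisfies (6.3).

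Take $Y$ to be the hyperplane at infinity, so that $\mathcal F_k^{dk-n}=\mathcal P_n$. Take $\nu$ equal to Lebesgue measure for $|x|\le R$, and no larger than it elsewhere.

The substitution $w=tx$ identifies $\mathcal M$ with $(\mathbb P^m\times\mathbb C)\setminus\{(0,0)\}$, and

$$\Psi(x,t)=\tilde U(tx,t)-d\log|t|^2$$

is a smooth psh weight on its part over $\overline{\mathbb D}$. It is a competitor, because $t\mapsto\tilde U(tx,t)$ is subharmonic with boundary value $\varphi(x)$. By Lemma 1.1, the leaves with $0<G<\lambda_0+1$ form a regular region, on which $H=d-G$.

It remains to control $H$ at the other points of $\mathbb P^m$.

- At the origin, $\Phi\ge\Psi$ gives $H(0)\ge d$.
- If $G(x,1)\ge\lambda_0+1$, the curve $\rho\mapsto(\rho x,\rho)$ crosses every level of $G$ in $(0,\lambda_0+1)$. Convexity of $\Phi$ in $r$ then gives $H(x)\le d-\lambda_0-1$.
- On $Y$ we have $H=0$, by Lemma 1.2.

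So $d-\lambda$ is a regular level for every $0<\lambda\le\lambda_0$.

Finally, every $p\in\mathcal P_n$ satisfies

$$|p(x)|^2\le C|x|^{2n}\int_{|x'|\le2}|p|^2\qquad\text{for }|x|\ge1.$$

By (6.3), the region $|x|\ge R$ carries an exponentially small fraction of $\|p\|^2$, both for $(Q,d^{2m}x)$ and for $(\varphi,\nu)$. The two norms on $\mathcal P_n$ therefore agree up to a factor $1+O(e^{-\epsilon k})$, also after multiplying the measures by $e^{sf}$. Hence the densities on $\{|x|\le R\}$ and the logarithms of the Gram determinants agree up to $O(k^{-\infty})$. This proves part (1).

For part (2), put $Q_s=(1-s)|x|^2+sQ$ for $0\le s\le1$. These weights satisfy uniform Hessian bounds, so the construction above is smooth and uniform in $s$. If $\Pi_{k,n,s}(x)$ is the density of $\mathcal P_n$ for $Q_s$, then

$$\frac d{ds}\log Z_{k,n}(Q_s)=-k\int\big(Q-|x|^2\big)\,\Pi_{k,n,s}(x)\,d^{2m}x.$$

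The integrand may be cut off outside a large ball with exponentially small error. Applying (0.3) and integrating in $s$ completes the proof. ∎
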